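\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,enumerate}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{claim}[theo]{Claim}
\newtheorem{construct}[theo]{Construction}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}
\newcommand{\sub}{\subseteq}
\newcommand{\nN}{\overline{N}}
\newcommand{\nD}{\overline{\Delta}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\disc}{disc}

\title{A Bollob\'as--Eldridge--Catlin theorem for polynomially large degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Bollob\'as--Eldridge--Catlin conjecture asserts that two $n$-vertex graphs with maximum degrees $\Delta_1$ and $\Delta_2$ pack whenever $(\Delta_1+1)(\Delta_2+1)\le n+1$. Lin and Yang recently proved this for fixed $\Delta_1$ and large $n$. We prove the exact conjecture whenever $\Delta_1\le n^c$, where $c>0$ is an absolute constant. The proof adapts the barrier analysis of Keevash and Mycroft from clique packings to general spanning subgraphs, using a fixed point argument in place of linear programming.
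\end{abstract}
\maketitle

\section{Introduction}

Two graphs on $n$ vertices \emph{pack} if $K_n$ contains edge-disjoint copies of them. A central conjecture in extremal graph theory, due to Bollob\'as and Eldridge~\cite{BE} and to Catlin~\cite{Ca}, says that graphs with maximum degrees $\Delta_1$ and $\Delta_2$ pack whenever
\begin{equation}\label{eq:bec}
(\Delta_1+1)(\Delta_2+1)\le n+1.
\end{equation}
Equivalently, an $n$-vertex graph $G$ with $\delta(G)\ge((k-1)n-1)/k$ should contain every $n$-vertex graph $H$ with $\Delta(H)\le k-1$. The case in which $H$ is a disjoint union of copies of $K_k$ is the Hajnal--Szemer\'edi theorem~\cite{HS}.

Sauer and Spencer~\cite{SS} showed that $2\Delta_1\Delta_2<n$ is sufficient for packing. Kaul, Kostochka and Yu~\cite{KKY} improved this to $(\Delta_1+1)(\Delta_2+1)\le 0.6n+1$ when $\Delta_1,\Delta_2\ge300$, and Kun~\cite{Ku} announced that $\Delta_1\Delta_2<(1-\eps)n$ suffices when both degrees are large in terms of $\eps$. The exact conjecture was proved for $\Delta_1=2$ by Aigner and Brandt~\cite{AB} (see also~\cite{AF}), and for $\Delta_1=3$ and large $n$ by Csaba, Shokoufandeh and Szemer\'edi~\cite{CSS}. There are also exact results which assume bipartiteness~\cite{Cs}, small degeneracy~\cite{BKN} or the absence of short even cycles~\cite{CK}. The closest result to ours is the recent theorem of Lin and Yang~\cite{LY}, which gives the conjecture for every fixed $\Delta_1$ and all sufficiently large $n$. We show that $\Delta_1$ may be as large as a power of~$n$.

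\begin{theo}\label{main}
There is an absolute constant $C$ such that any two graphs on $n\ge\Delta_1^{C}$ vertices whose maximum degrees $\Delta_1,\Delta_2$ satisfy \eqref{eq:bec} pack.
\end{theo}

This is not the whole conjecture: the case in which both degrees exceed $n^{1/C}$ is not covered. On the way to Theorem~\ref{main} we show that the degree bound can be lowered for graphs with no $K_k$.

\begin{theo}\label{brooks}
There is an absolute constant $C$ such that the following holds for $k\ge3$ and $n\ge k^C$. Every $n$-vertex graph $G$ with $\delta(G)\ge(1-1/k-k^{-C})n$ contains every $K_k$-free $n$-vertex graph $H$ with $\Delta(H)\le k-1$.
\end{theo}

The following well-known example shows that \eqref{eq:bec} cannot be weakened.

\begin{construct}\label{sharp}
Let $k,m\ge2$ and $n=km-2$. Let $H$ be the disjoint union of $m-1$ copies of $K_k$ and one $K_{k-2}$, and let $F$ be the disjoint union of $k-1$ copies of $K_m$ and one $K_{m-2}$.
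\end{construct}

In a packing of $H$ and $F$, each of the $m-1$ copies of $K_k$ would have to meet all $k$ cliques of $F$. This is impossible, as one of those cliques has only $m-2$ vertices.

Section~\ref{sec:bar} describes the ideas that we take from Keevash and Mycroft~\cite{KM,KM2} and lists our tools, and Section~\ref{sec:out} sketches the argument. Theorem~\ref{brooks} is proved in Sections~\ref{sec:space} and~\ref{sec:div}. Sections~\ref{sec:last} and~\ref{sec:rows} deal with graphs that consist mostly of copies of $K_k$, and Section~\ref{sec:proof} deduces Theorem~\ref{main}.

\medskip
\noindent{\bf Notation.} We write $|G|$ for the order of $G$, and $N[v]=N(v)\cup\{v\}$. In a host graph $G$ we put $\nN(x)=V(G)\sm N(x)$, so that $x\in\nN(x)$, and
\[\nD(G)=\max_x|\nN(x)|=|G|-\delta(G).\]
For a function $w$ on vertices, $w(S)=\sum_{x\in S}w(x)$. The integer $k\ge3$ is \emph{not} treated as a constant. Accordingly, $x\ll y$ means that $x\le(y/k)^{C}$ for a sufficiently large absolute constant $C$. Our hierarchies have bounded length, so they can all be satisfied once $n$ exceeds a fixed power of $k$.

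\section{Barriers to spanning embeddings}\label{sec:bar}

In any graph $G$,
\begin{equation}\label{eq:seq}
\text{any $j$ vertices have at least $|G|-j\nD(G)$ common neighbours.}
\end{equation}
When $\nD(G)$ is about $n/k$, a clique built one vertex at a time therefore has at least about $n,(k-1)n/k,\dots,n/k$ choices at successive steps. Keevash and Mycroft~\cite{KM2} showed that under such a degree sequence there are essentially only two obstructions to a perfect $K_k$-packing. A \emph{space barrier} is a set which cliques cannot cover in the correct proportion, as in Construction~\ref{sharp}. A \emph{divisibility barrier} is an arithmetic obstruction, such as two odd components when $k=2$. Their multipartite Hajnal--Szemer\'edi theorem~\cite{KM} is proved by cutting the host into \emph{rows} along its space barriers, packing each row, and gluing the packings together.

We follow this scheme. Their theorems cannot be applied here, as they concern cliques of fixed size, whereas our graph $H$ may be an expander of growing degree. Instead we use the theorems of Hall, Tutte, Dirac and Brouwer, the concentration inequalities of Hoeffding, Azuma and McDiarmid, and the next two results.

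\begin{theo}[\cite{HS}]\label{hs}
A graph of maximum degree less than $r$ can be partitioned into $r$ independent sets whose sizes differ by at most one.
\end{theo}

\begin{theo}[\cite{JL}]\label{jl}
Given $0<\theta<1$ and $N\ge2$ vectors in a Euclidean unit ball, there is a linear map to a Euclidean space of dimension $O(\theta^{-2}\log N)$ which changes the inner product of any two of the vectors (not necessarily distinct) by at most $\theta$.
\end{theo}

\section{Outline of the proof}\label{sec:out}

Suppose first that $H$ is $K_k$-free. In a random ordering of $V(H)$, a vertex of degree $k-1$ has a number of earlier neighbours that is uniform on $\{0,\dots,k-1\}$. This familiar observation (see~\cite{AS}) means that a greedy embedding of $H$ sees, on average, the same degree sequence as a clique. Give the vertices of $G$ priorities, and always take the legal vertex of highest priority. Then the vertices used have about as high an average priority as those left over, and $K_k$-freeness gives a small surplus. We use Brouwer's theorem to find priorities for which the leftover is evenly spread in $G$, so that the embedding can continue almost to the end.

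The main difficulty is that the greedy embedding is discontinuous: one changed choice can propagate through all of $H$. We first compress the priorities to $d$ parameters, where $d$ is much smaller than $n$. We then let each vertex of $H$ read these parameters on a much finer grid than its predecessors. Near any parameter value at most $d$ choices can change, and few edges of $H$ are violated. This device is modelled on Lebesgue's brick tilings and the Kolmogorov--Ostrand covers of dimension theory~\cite{Os}. We finish by absorption~\cite{RRS}, with vertex swaps of the kind used in~\cite{BMPP}.

For general $H$ we separate the $K_k$-components from the rest of the graph, $H'$. If $H'$ is not too small, we place the $K_k$-components on a random part of a clique packing of $G$, and apply Theorem~\ref{brooks} to what remains. (Lin and Yang~\cite{LY} also separate these components and use a clique partition of the host.) If $H'$ is small, we remove almost independent rows from $G$ one at a time, pack the last row, and glue. There may be $k$ rows, so we cannot afford a new constant for each of them. We avoid this by making each removal preserve the bound on $\nD$ exactly.

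\section{Greedy embeddings and space barriers}\label{sec:space}

Call $H$ \emph{saturated} if it is $K_k$-free, $\Delta(H)\le k-1$, and all but at most $k^2$ of its vertices have degree $k-1$. Any $K_k$-free graph with $\Delta(H)\le k-1$ can be made saturated by repeatedly joining two vertices of degree less than $k-1$ at distance at least $3$.

For each saturated $H$ on $n\ge 2k^2$ vertices we greedily fix a set $W$ of at least $n/(2k^3)$ vertices of degree $k-1$ at pairwise distance at least $4$. For each $v\in W$ we fix two non-adjacent neighbours $v',v''$ of $v$.

\subsection{Ordering the vertices}
Throughout this section $\beta=1/(10k^6)$ and $\gamma=\beta/(20k)$. Consider an ordering of $V(H)$ that begins with a set $A$. The \emph{back-degree} $d^-(v)$ is the number of earlier neighbours of $v$, and $v$ is a \emph{source} if $d^-(v)=0$. A vertex $v\in W$ is \emph{cheap} if $v'$ and $v''$ are sources outside $A$. The \emph{cost} of a vertex $v\notin A$ is
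\[c(v)=\begin{cases}d^-(v)/k-\beta&\text{if $v$ is cheap,}\\ d^-(v)/k&\text{otherwise.}\end{cases}\]
Thus $0\le c(v)\le1-1/k$, and only sources have cost $0$.

\begin{lemma}\label{order}
Suppose that $1/n\ll\alpha\ll1/k$. Let $H$ be a saturated graph on $n$ vertices and let $A\sub V(H)$ with $|A|\le\alpha n$. Then $V(H)$ has an ordering beginning with $A$ such that
\begin{enumerate}[(i)]
\item every increasing path in $H-A$ has at most $\sqrt n+1$ vertices, and
\item for each $\sigma\in[0,1]$, at least a $\sigma$-proportion of the vertices outside $A$ have cost at most $\max\{\sigma-\gamma,0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Begin by ordering all of $V(H)$ according to independent uniform labels in $[0,1]$. Let $a_j$ count the vertices of back-degree less than $j$. Then $\E a_j\ge jn/k$ for $1\le j\le k-1$.

For $2\le j\le k-1$, let $g_j$ count those $v\in W$ with $d^-(v)=j$ for which $v',v''$ are sources. With probability at least $2/(9k^2)$, the vertices $v',v''$ are the first two of $N[v]\cup N[v']\cup N[v'']$. Given this, both are sources and $d^-(v)$ is uniform on $\{2,\dots,k-1\}$. So $\E g_j\ge n/(9k^6)$.

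Let $g_1$ count those $v\in W$ for which $N[v'']$ contains no source. This holds if $N[v'']\cup\{v'\}$ begins with $v',v,v''$ in that order, so $\E g_1\ge n/(2k^6)$.

Changing one label changes each count by at most $k^2$. Also, the expected number of increasing paths on $\ell$ vertices is at most $nk^\ell/\ell!$. By McDiarmid's inequality we can therefore fix an ordering in which $a_j\ge jn/k-n^{2/3}$ and $g_j\ge\beta n$ for all $1\le j\le k-1$, and increasing paths have at most $\sqrt n$ vertices.

For $\lceil\beta n/(10k)\rceil$ of the vertices $v$ counted by $g_1$, move $v''$ to the front. The moved vertices form an independent set, so each becomes a new source, and no source is lost. Then move $A$ to the front, and discard from the counts all vertices of $A$ and all triples $v,v',v''$ meeting $A$. Now (i) holds. Moving a vertex affects back-degrees only in its closed neighbourhood, and the triples are disjoint. Hence, for $2\le j\le k-1$, we now have
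\[a_1\ge(1/k+\gamma)n,\qquad a_j\ge(j/k-\beta/4)n,\qquad g_j\ge3\beta n/4.\]

For (ii), put $x=\max\{\sigma-\gamma,0\}$. If $x\ge1-1/k$ then every cost is at most $x$. Otherwise $(j-1)/k\le x<j/k$ for some $j\le k-1$. If $j=1$ or $x<j/k-\beta$, then at least $a_j\ge(x+\gamma)n$ vertices have cost at most $x$. In the remaining case at least $a_j+g_j\ge(x+\gamma)n$ vertices do.
\end{proof}

\subsection{Choosing the priorities}
The next lemma is the main step of the paper.

\begin{lemma}\label{almost}
Suppose that $1/n\ll\eps\ll\alpha\ll1/k$. Let $H$ and $G$ be graphs on $n$ vertices such that $H$ is saturated and $\nD(G)\le(1/k+\alpha)n$. Let $A\sub V(H)$ with $|A|\le\alpha n$. Then every embedding $\phi_0$ of $H[A]$ in $G$ extends to an embedding of $H-L$, for some $L\sub V(H)\sm A$ with $|L|\le\eps n$.
\end{lemma}

\begin{proof}
Choose $\zeta,\eta$ with $1/n\ll\zeta\ll\eta\ll\eps$. Let $V'=V(G)\sm\phi_0(A)$ and $n'=|V'|$. Order $V(H)$ by Lemma~\ref{order}.

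Call distinct vertices $x,y$ of $G$ \emph{close} if $|\nN(x)\cup\nN(y)|\le(2/k-\beta)n$. Any $2k$ vertices include a close pair. Indeed, otherwise their sets $\nN(x)$ have size at least $(1/k-2\beta)n$ and pairwise intersections of size at most $2\beta n$, so their union has size at least $(2-4k\beta-4k^2\beta)n>n$.

Partition $V(H)\sm A$ into \emph{units}: the pairs $\{v',v''\}$ with $v$ cheap, and singletons. The \emph{level} of a vertex is the order of a longest increasing path in $H-A$ ending there. There are at most $\sqrt n+1$ levels, each is independent, and all the pairs lie in the first. List the units as $e_1,e_2,\dots$ by increasing level; this does not change which end of an edge comes first.

We also rank the units $1,2,\dots$ by non-decreasing cost, where pairs have cost $0$. Let $T$ be maximal such that the units of rank at most $T$ contain at most $n'-\eps n/2$ vertices.

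\medskip
\noindent{\bf The parameter space.}
Let $\cS$ consist of the sets $V'\cap(\nN(y_1)\cup\dots\cup\nN(y_j))$ with $0\le j\le k-1$, so $|\cS|\le n^k$. Let $\Sigma$ be the simplex of probability distributions on $\cS$. For $\mu\in\Sigma$ put $w^\mu=\sum_S\mu_S\one_S\in[0,1]^{V'}$.

Apply Theorem~\ref{jl} to the vectors $\one_S/\sqrt n$. This gives $d\le n^{1/10}$ and a linear map $\pi:\R^{V'}\to\R^{d-1}$ which changes each $\langle\one_S,\one_{S'}\rangle$ by at most $\zeta^2n/4$. If $\pi w^\mu=\pi w^\nu$, then expanding the square and using $\|\mu-\nu\|_1\le2$ gives $\|w^\mu-w^\nu\|_2^2\le\zeta^2n$. By Cauchy--Schwarz,
\begin{equation}\label{eq:fibre}
\pi w^\mu=\pi w^\nu\quad\Longrightarrow\quad\|w^\mu-w^\nu\|_1\le\zeta n.
\end{equation}

Let $P_0$ be the polytope $\{\pi w^\mu:\mu\in\Sigma\}$, and let $P=P_0\times[0,T]\sub\R^d$. For $p=(z,\tau)\in P$ choose a \emph{priority function} $w_p\in\{w^\mu:\mu\in\Sigma\}$ with $\pi w_p=z$, depending continuously on $p$. To do so, triangulate $P_0$, choose preimages of the vertices, and extend affinely. Fix $0<\rho_0<1/2$ such that $\|w_p-w_{p'}\|_\infty\le\zeta$ whenever $\|p-p'\|_\infty\le\rho_0$.

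\medskip
\noindent{\bf The subdivisions.}
Fix an axis-parallel box containing $P$. For each unit in turn we form a new partition of this box into half-open boxes, by a sequence of \emph{cuts}. A cut splits one current box in two along a hyperplane $x_j=c$. We never use the same hyperplane for two cuts, whether for the same unit or for different units. This restriction still allows arbitrarily fine partitions.

We make all sides of the boxes of $e_i$ shorter than $\rho_{i-1}$. We then choose $0<\rho_i\le\rho_{i-1}$ so that any two parallel hyperplanes used so far are more than $2\rho_i$ apart.

Let $B_i(p)=\{p':\|p'-p\|_\infty\le\rho_i\}$. At most $d$ of the hyperplanes used for $e_1,\dots,e_i$ meet $B_i(p)$. Only a cut along one of these can increase the number of boxes meeting $B_i(p)$, and it does so by at most one. So for every $p\in P$,
\begin{equation}\label{eq:boxes}
\sum_{j\le i}\big(\#\{\text{boxes of $e_j$ meeting $B_i(p)$}\}-1\big)\le d.
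\end{equation}
Note also that for $j>i$, the box of $e_j$ containing $p$ lies inside $B_i(p)$.

\medskip
\noindent{\bf The placements.}
We define partial maps $\phi_p:V(H)\to V(G)$ extending $\phi_0$, for all $p\in P$ simultaneously. Take the units $e=e_1,e_2,\dots$ in turn. For each box $Q$ of $e$ that meets $P$, fix a point $p_Q=(z_Q,\tau_Q)\in Q\cap P$. An injection $e\to V'$ is \emph{legal on $Q$} if it satisfies the following conditions.
\begin{itemize}
\item It avoids every vertex used by an earlier unit at any point of $Q\cap P$.
\item If $e$ is a pair, its image is a close pair.
\item If $e=\{v\}$, its image is adjacent to $\phi_{p_Q}(u)$ for every earlier neighbour $u$ of $v$ at which $\phi_{p_Q}$ is defined.
\end{itemize}
Call $e$ \emph{active} at the points of $Q\cap P$ if its rank is at most $\tau_Q$. In that case choose a legal injection, if there is one, that maximises the minimum of $w_{p_Q}$ on its image. Use it to define $\phi_p$ on $e$ for all $p\in Q\cap P$. If $e$ is inactive or has no legal injection, it stays unplaced on $Q\cap P$.

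Each $\phi_p$ is injective. At $p=(z,\tau)$, units of rank at most $\tau-1/2$ are active, and units of rank at least $\tau+1/2$ or more than $T$ are not. So the active units form an initial segment of the ranking, and the set $U_p\sub V'$ of unused vertices has size at least $\eps n/2$. For $w\in\R^{V'}$ define
\[\disc_p(w)=w(U_p)-\frac{|U_p|}{n'}\,w(V').\]

\begin{claim}\label{cl1}
For each $p\in P$, the map $\phi_p$ becomes an embedding after at most $2d(\sqrt n+1)$ vertices outside $A$ are removed from its domain. Moreover, for each $S\in\cS$ there is a continuous $f_S:P\to\R$ with $|f_S(p)-\disc_p(\one_S)|\le4d$ for all $p$.
\end{claim}

To see this, consider a level, with last unit $e_i$. Remove those of its units which have more than one box meeting $B_i(p)$; by \eqref{eq:boxes} there are at most $d$. Let $u$ be a remaining placed vertex of the level, and let $v$ be a later placed neighbour, whose box containing $p$ is $Q$. Then $p_Q\in B_i(p)$, so $\phi_p(u)=\phi_{p_Q}(u)$, and this vertex is adjacent to $\phi_p(v)$. Edges meeting $A$ are always respected. Doing this for every level proves the first statement.

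Next, by \eqref{eq:boxes} for the last unit, every $p$ has an open neighbourhood on which all but $d$ units are placed in a constant way. There the unused set differs from $U_p$ in at most $4d$ vertices, so the discrepancy of $\one_S$ differs from $\disc_p(\one_S)$ by at most $4d$. Cover $P$ by finitely many such neighbourhoods, and average their central values by a partition of unity. This gives $f_S$, and proves Claim~\ref{cl1}.

\begin{claim}\label{cl2}
Suppose that $\disc_p(\one_S)\le2\eta n$ for all $S\in\cS$. Then every unit active at $p$ is placed, and $\disc_p(w_p)\le3\zeta n$.
\end{claim}

Write $U=U_p$ and $I=V'\sm U$. Let $e$ be an active unit and $Q$ its box containing $p$. By \eqref{eq:boxes}, the first condition for legality excludes at most $2d$ vertices of $U$. So if $e$ has cost $0$, any $2d+2k$ vertices of $U$ contain the image of a legal injection.

Otherwise $e=\{v\}$, and the adjacency condition excludes a set $S\in\cS$ with $|S|\le(c(v)+k\alpha)n$. For cheap $v$ this holds because $v',v''$ are either both unplaced at $p_Q$ or placed on a close pair. By hypothesis,
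\[|U\cap S|\le\big(c(v)+3k\alpha+4\eta/\eps\big)|U|\le(c(v)+\gamma/2)|U|.\]
Hence every subset of $U$ of size at least $(c(v)+\gamma)|U|$ contains a legal image for $v$. In particular all active units are placed, so $I$ is the image of an initial segment of the ranking. Such a segment inherits Lemma~\ref{order}(ii), since the ranking is by cost.

For $t\in[0,1]$ let $Y_t=\{x\in U:w_p(x)\ge t\}$ and $\sigma_t=|Y_t|/|U|$. If $\sigma_t\ge\zeta$, then every active unit of cost at most $\max\{\sigma_t-\gamma,0\}$ has a legal injection into $Y_t$. By the choice of $\rho_0$, the vertices that this unit actually receives have $w_p\ge t-2\zeta$. So for every $t$, at least $(\sigma_t-\zeta)|I|$ vertices $x\in I$ satisfy $w_p(x)+2\zeta\ge t$. Integrating over $t$ gives
\[w_p(I)\ge\frac{|I|}{|U|}w_p(U)-3\zeta|I|.\]
Since $\disc_p(w_p)=(|I|w_p(U)-|U|w_p(I))/n'$, this proves Claim~\ref{cl2}.

\medskip
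\noindent{\bf The fixed point.}
For $(\mu,\tau)\in\Sigma\times[0,T]$ put $p=(\pi w^\mu,\tau)$, $f=(f_S(p))_{S\in\cS}$ and $f^*=\max_Sf_S(p)$. Send $(\mu,\tau)$ to the point of $\Sigma\times[0,T]$ nearest to
\[(\mu+f,\ \tau+\eta n-f^*).\]
This map is continuous, so by Brouwer's theorem it has a fixed point. At that point $\langle f,\nu-\mu\rangle\le0$ for all $\nu\in\Sigma$, so $\sum_S\mu_Sf_S(p)=f^*$. Furthermore, $\tau=0$ if $f^*>\eta n$, and $\tau=T$ if $f^*<\eta n$.

If $\tau=0$ then $U_p=V'$, and so $f^*\le4d$. Therefore $f^*\le\eta n$ in all cases, and Claim~\ref{cl2} applies. With \eqref{eq:fibre} it gives
\[f^*\le\disc_p(w^\mu)+4d\le\disc_p(w_p)+\zeta n+4d\le5\zeta n<\eta n.\]
So $\tau=T$, and all units of rank less than $T$ are placed. By Claim~\ref{cl1} we obtain an embedding which misses at most $\eps n/2+4+2d(\sqrt n+1)\le\eps n$ vertices.
\end{proof}

\section{Absorption and divisibility barriers}\label{sec:div}

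Divisibility causes no difficulty if any vertex of $G$ can take over the role of any other. Say that a graph $J$ is \emph{$(\alpha,\xi)$-mobile} in $G$ if, for every $X\sub V(G)$ with $|X|\le\alpha|G|$, there is a random embedding of $J$ in $G-X$ such that, for all $x,y\in V(G)$, the image lies in $N(x)\cap N(y)$ with probability at least $\xi$.

\begin{lemma}\label{absorb}
Suppose that $1/n\ll\eps\ll\alpha\ll\xi\le1$ and $1\le b\le k$. Let $H$ and $G$ have $n$ vertices, and suppose that any $b-1$ or fewer vertices of $G$ have at least $n/(2k)$ common neighbours. Let $Z$ be a set of $\lfloor\alpha n/k\rfloor$ vertices of $H$ of degree less than $b$, at pairwise distance at least $4$, such that $H[N(z)]$ is $(\alpha,\xi)$-mobile in $G$ for each $z\in Z$. Put $A=\bigcup_{z\in Z}N[z]$.

Then $H[A]$ has an embedding $\phi_0$ in $G$ with the following property. If $\phi_0$ extends to an embedding of $H-L$, where $L\sub V(H)\sm A$ consists of at most $\eps n$ vertices of degree less than $b$, then $G$ contains $H$.
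\end{lemma}

\begin{proof}
The sets $N[z]$ are disjoint, with no edges between them, and we embed them in turn. First embed $H[N(z)]$ by mobility, avoiding the vertices already used. Then send $z$ to a uniformly random unused common neighbour of that image.

Let $S$ be the common neighbourhood of at most $b-1$ vertices of $G$, and let $y\in V(G)$. Say that $z$ \emph{serves} $(S,y)$ if $\phi_0(z)\in S$ and $\phi_0(N(z))\sub N(y)$. Whatever happened earlier, each unused $x\in S$ has probability at least $\xi/n$ of being the image of $z$ with $\phi_0(N(z))\sub N(y)$. So $z$ serves $(S,y)$ with conditional probability at least $\xi/(3k)$. There are at most $(n+1)^k$ pairs $(S,y)$. By Azuma's inequality we can fix $\phi_0$ so that each is served by at least $\xi|Z|/(6k)>\eps n$ vertices.

Given an embedding of $H-L$ extending $\phi_0$, add the vertices $v\in L$ one by one. Let $y$ be an unused vertex, and let $S$ be the common neighbourhood of the images of the embedded neighbours of $v$. Choose $z\in Z$ which serves $(S,y)$ and has not yet been moved. Move $z$ to $y$, and send $v$ to $\phi_0(z)$. No vertex of $Z$ has a neighbour in $L\cup Z$, so the map remains an embedding.
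\end{proof}

We will verify mobility with the telescoping product
\begin{equation}\label{eq:prod}
\prod_{j=2}^{k-1}\Big(1-\frac{2}{j+1/2}\Big)=\frac{3/4}{(k-3/2)(k-1/2)}\ge\frac{3}{4k^2}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{brooks}]
Let $1/n\ll\eps\ll\alpha\ll1/k$, and suppose that $\nD(G)\le m:=(1/k+\alpha)n$. We may assume that $H$ is saturated.

We claim that $H[N(z)]$ is $(\alpha,1/(7k^2))$-mobile for each $z\in W$. List $N(z)$ with $z',z''$ last. Send each vertex in turn to a uniformly random unused vertex of $G-X$ adjacent to the images of its earlier neighbours. By \eqref{eq:seq}, for $i\le k-2$ the $i$th vertex has at least $(k-i+1/2)m$ choices. The last has at most $k-3$ earlier neighbours, so it has at least $5m/2$ choices. At each step at most $2m$ choices lie outside $N(x)\cap N(y)$. By \eqref{eq:prod}, the image lies in $N(x)\cap N(y)$ with probability at least $3/(20k^2)$, as claimed.

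Apply Lemma~\ref{absorb} with $b=k$ and $Z\sub W$. By Lemma~\ref{almost} the resulting $\phi_0$ extends to all but $\eps n$ vertices of $H$, so $G$ contains $H$.
\end{proof}

\section{Packing the last row}\label{sec:last}

A \emph{$(b,M)$-packing} of a graph is a partition of its vertex set into $M$ cliques, each with $b$ or $b+1$ vertices. We call the latter \emph{large}, and allow empty cliques when $b=0$. In this section we find such packings in hosts with no large sparse set. We start with a fractional version, proved by the greedy separation argument of~\cite{KM2} with one modified step.

\begin{lemma}\label{frac}
Suppose that $1/M\ll\beta\ll\gamma\ll1/k$ and $1\le b\le k$. Let $G$ have $\lambda M$ vertices, where $b\le\lambda\le b+1$. Suppose that $\nD(G)\le(1+\beta)M$ and that every set of at least $(1-\gamma)M$ vertices contains an edge. Then there is a random clique $K$, with $b$ or $b+1$ vertices, which contains each vertex with probability exactly $1/M$.
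\end{lemma}

\begin{proof}
By the separating hyperplane theorem it suffices to find, for each $w:V(G)\to\R$, a random clique of these sizes with $\E w(K)\ge w(V(G))/M$. List the vertices by decreasing $w$, and give the $i$th vertex \emph{position} $i/M$. By partial summation it is enough to arrange that $\E|K|=\lambda$, and that $\E|K\cap S|\ge|S|/M$ for each initial segment $S$.

Put $\zeta=2k\beta$ and $\rho=\gamma/2$. Choose $J\in\{0,\dots,b\}$ at random, giving each non-zero value probability $\rho$. Build a clique $x_1,x_2,\dots$ by always taking the first common neighbour of the vertices already chosen, with one exception. If $J\ge1$, take $x_Jx_{J+1}$ to be an edge among the first $\lceil(1-\gamma)M\rceil$ common neighbours of $x_1,\dots,x_{J-1}$.

By \eqref{eq:seq}, the vertices $x_1,\dots,x_b$ exist, and $x_{b+1}$ exists if $J=b$ or $\lambda\ge b+\zeta$. For $i\ne J$ the position of $x_i$ is at most $i-1+\zeta$. If $J\ge1$, both $x_J$ and $x_{J+1}$ have position at most $J-\gamma/2$.

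Let $K$ consist of $x_1,\dots,x_b$, together with $x_{b+1}$ on an event of probability $\lambda-b$ which either contains or is contained in the event $J=b$. This is well defined since $\rho\ge\zeta$, and $\E|K|=\lambda$. Now let $S$ be an initial segment of size $\sigma M>0$.
\begin{itemize}
\item If $\sigma\ge b+\zeta$, then $K\sub S$, so $\E|K\cap S|=\lambda\ge\sigma$.
\item If $j-\gamma/2\le\sigma\le j+\zeta$ with $1\le j\le b$, then $x_1,\dots,x_j\in S$, and $x_{j+1}\in S$ when $J=j$. So $\E|K\cap S|\ge\min\{j+\rho,\lambda\}\ge\sigma$.
\item Otherwise there is $1\le j\le b$ with $\sigma<j-\gamma/2$ such that $j=1$ or $\sigma>j-1+\zeta$. Then $x_1,\dots,x_{j-1}\in S$, and $x_j\in S$ unless $J=j$. So $\E|K\cap S|\ge j-\rho\ge\sigma$.\qedhere
\end{itemize}
\end{proof}

Given $m$ and $\gamma$, a \emph{sparse set} is a set of $m-1$ vertices spanning at most $\gamma m^2$ edges.

\begin{lemma}\label{lastrow}
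Suppose that $1/m\ll\alpha\ll\gamma\ll1/k$ and $1\le b\le k$. Let $G$ be a graph with no sparse set such that $\nD(G)\le m$ and $bm-1\le|G|\le(b+1/4)m$. Let $X\sub V(G)$ with $|X|\le m/10$. Let $H_0$ be a graph with $|H_0|\le\alpha m$ and $\Delta(H_0)\le b-1$. Let $M$ be an integer such that $(1-\alpha)m\le M\le m$ and $s:=|G|-|H_0|-bM\ge0$. Then $H_0$ can be embedded in $G-X$ so that the rest of $G$ has a $(b,M)$-packing.
\end{lemma}

\begin{proof}
Choose new parameters with $1/m\ll\eps\ll\alpha\ll\xi\ll\beta\ll\gamma$. Note that $s\le m/3$. As $G$ has no sparse set,
\begin{equation}\label{eq:dense}
\text{any set of at least $(1-\gamma/2)m$ vertices spans at least $\gamma m^2/2$ edges.}
\end{equation}
So $G$ contains a $K_{b+1}$ avoiding any given $\gamma m/4$ vertices: choose $b-1$ vertices greedily, and then an edge among their common neighbours. Also, $H_0$ embeds greedily in $G-X$ by \eqref{eq:seq}.

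\medskip
\noindent{\bf Case 1: $b=2$ and $s<\beta m$.}
We need a spanning copy of the disjoint union of $H_0$, $s$ triangles and $M-s$ edges. If all its components have even order then it is a perfect matching. In that case $|G|$ is even, so $|G|\ge2m$ and $\delta(G)\ge|G|/2$. Then $G$ has a perfect matching, and we assign to $H_0$ some edges of it that miss $X$.

Otherwise some component $R$ is a single vertex or a triangle. Embed $H_0$ in $G-X$ and then the $s$ triangles. The remaining graph $G'$ has even order at most $2m$, and $\delta(G')\ge(1-3\beta)m$. We are done unless $G'$ has no perfect matching. Then Tutte's theorem gives a set $Z$ such that $G'-Z$ has at least $|Z|+2$ odd components.

Taking one vertex from each component gives an independent set, so $|Z|\le(1-\gamma/2)m$ by \eqref{eq:dense}. Every component therefore has at least $\gamma m/4$ vertices, whence $|Z|\le8/\gamma$. It follows that every component has at least $0.9m$ vertices. So $Z=\emptyset$, and $G'$ has exactly two components, each of order at most $(1+3\beta)m$.

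Release the vertices occupied by $R$, and match them to distinct neighbours in $G'$. As $|R|$ is odd, exactly one component of $G'$ now has an odd number of unused vertices. Embed $R$ greedily in these vertices, avoiding $X$. What is left of each component has a perfect matching by Dirac's theorem.

\medskip
\noindent{\bf Case 2: $b\ne2$ or $s\ge\beta m$.}
Embed $H_0$ in $G-X$, and let $G^*$ be the rest of $G$. Let $H^*$ be the disjoint union of $s$ copies of $K_{b+1}$ and $M-s$ copies of $K_b$. We must embed $H^*$ in $G^*$.

We first check that $K_{b-1}$ is $(\alpha,\xi)$-mobile in $G^*$. This is trivial for $b=1$. For $b=2$, any two vertices have at least $2M+s-2m\ge\beta m/2$ common neighbours, so a uniformly random permitted vertex will do. For $b\ge3$, choose $b-3$ vertices of a clique by the random greedy rule, and then a uniformly random edge among their permitted common neighbours. The $i$th vertex has at least $(b-i+1/2)m$ choices. So by \eqref{eq:prod} the first $b-3$ vertices lie in $N(x)\cap N(y)$ with probability at least $3/(4k^2)$. By \eqref{eq:seq} and \eqref{eq:dense}, the edge then also lies there with probability at least $\gamma/(4k^2)$.

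Apply Lemma~\ref{absorb} to $H^*$ and $G^*$, taking the vertices of $Z$ from distinct $K_b$-components. The resulting $\phi_0$ embeds at most $2\alpha m$ of these components. Fix a multiple $r$ of $b$ with $\eps m/(10k)\le r\le\eps m/(5k)$, and reserve $r$ disjoint copies of $K_{b+1}$ in $G^*$ outside the image of $\phi_0$. The set $U_0$ of remaining vertices has size $bM_0+s$ for an integer $M_0$ with $(1-4\alpha)m\le M_0\le m$.

Taking non-neighbourhoods in $G$, put
\[S_x=\{y\in\nN(x):|\nN(x)\cap\nN(y)|\ge(1-\gamma/4)m\}.\]
Each vertex of $S_x$ has at most $\gamma m/4$ neighbours in $S_x$, so \eqref{eq:dense} gives $|S_x|<(1-\gamma/2)m$. Let $\cS$ consist of $V(G)$, the sets $S_x$, and the sets $\nN(x)\cap\nN(y)$, including those with $x=y$. Call a pair $(U,M')$ \emph{typical} if $|U|\ge bM'$ and
\[\big|\,|U\cap S|/M'-|S|/m\,\big|\le\beta\quad\text{for all }S\in\cS.\]
The pair $(U_0,M_0)$ satisfies this with $\beta/2$ in place of $\beta$.

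Suppose that $(U,M')$ is typical and $M'\ge r$. Then $|U|\le(b+1)M'$ and $\nD(G[U])\le(1+\beta)M'$. Moreover, $U$ has no independent set $Y$ of size at least $(1-\gamma/5)M'$. For if $x,y\in Y$ then $Y\sub\nN(x)\cap\nN(y)$, so typicality gives $y\in S_x$. Thus $Y\sub S_x$, and typicality contradicts the bound on $|S_x|$. So Lemma~\ref{frac} applies to $G[U]$, with $M'$ and $\gamma/5$ in place of $M$ and $\gamma$.

Start from $(U_0,M_0)$. While the current pair is typical and $M'>r$, remove from $U$ a random clique given by Lemma~\ref{frac}, and decrease $M'$ by one. The inequality $|U|\ge bM'$ is preserved, since in the case of equality the clique has $b$ vertices with probability one. For each $S\in\cS$, the ratio $|U\cap S|/M'$ is a martingale with at most $m$ steps, each of size at most $(k+1)/r$. By Azuma's inequality, with positive probability none of these ratios ever moves by more than $\beta/2$. We then reach a typical pair $(U,r)$.

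Write $|U|=br+s'$, where $0\le s'\le r$. We have removed exactly $s-s'$ large cliques. Adding $s'$ reserved cliques, we obtain an embedding of part of $H^*$ which extends $\phi_0$ and includes all its $K_{b+1}$-components. It misses at most $2(b+1)r\le\eps|G^*|$ vertices, so $G^*$ contains $H^*$ by the choice of $\phi_0$.
\end{proof}

\section{Removing sparse rows}\label{sec:rows}

The next lemma removes one row. We deal with its bad vertices by deleting a few edges from the remaining graph, so that no clique there can contain two of them. The bad vertices have enough spare degree for this to leave the bound on $\nD$ intact.

\begin{lemma}\label{row}
Suppose that $1/m\ll\alpha\ll\gamma\ll\zeta\ll1/k$. Let $G$ be a graph with $\nD(G)\le m$ which has a sparse set. Then there are sets $A,X\sub V(G)$ with $(1-\zeta)m\le|A|\le m$ and $|X|\le\zeta m$, and a spanning subgraph $G'$ of $G-A$ with $\nD(G')\le m$, such that the following hold.
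\begin{enumerate}[(i)]
\item Every vertex outside $A\cup X$ has at most $\zeta m$ non-neighbours in $A$.
\item Let $A'$ be obtained from $A$ by removing at most $\alpha m$ vertices, none in $X$. Then any $|A'|$ disjoint cliques of $G'$, each with between $0$ and $k$ vertices, can be extended to disjoint cliques of $G$ by adding one vertex of $A'$ to each.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $S$ be a sparse set. A vertex of $S$ with $g$ neighbours in $S$ has at most $g+1$ non-neighbours outside $S$. So at most $3\gamma m^2$ non-edges leave $S$. Put
\[A^*=\{x:|\nN(x)\cap S|\ge m/2\},\qquad B=V(G)\sm A^*.\]
Then $|A^*\sm S|\le6\gamma m$ and $|S\sm A^*|\le5\gamma m$. Hence at most $14\gamma m^2$ non-edges join $A^*$ to $B$, and each vertex has at most $0.6m$ non-neighbours on the opposite side. Call a vertex \emph{bad} if it has more than $\zeta m$ such non-neighbours, and \emph{good} otherwise. There are at most $28\gamma m/\zeta$ bad vertices.

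Let $t=\max\{|A^*|-m,0\}\le6\gamma m$, so $\delta(G[A^*])\ge t$. As in the row-balancing step of~\cite{KM}, there is a matching $u_1v_1,\dots,u_tv_t$ in $G[A^*]$ with every $u_i$ good. Indeed, take a largest matching in which each edge has a good end, and suppose that it has fewer than $t$ edges. Take two uncovered good vertices of $A^*$. All their neighbours in $A^*$ are covered, so together they send at least three edges to some matching edge. That edge can be replaced by two, a contradiction.

Let $A=A^*\sm\{v_1,\dots,v_t\}$, and let $X$ consist of the bad vertices and all the $u_i$ and $v_i$. The size bounds and (i) are immediate. Form $G'$ from $G-A$ by deleting all edges inside $X$, and all edges $v_ix$ with $x\in B$ and $u_ix\notin E(G)$.

We check that $\nD(G')\le m$. A good vertex of $B$ gains $v_i$ as a non-neighbour only if it loses the non-neighbour $u_i$. A bad vertex of $B$ had fewer than $m-\zeta m$ non-neighbours in $B$, and all its other non-neighbours in $G'$ lie in $X$. Finally, each $v_i$ has at most $0.6m+\zeta m+|X|\le m$ non-neighbours in $G'$.

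For (ii), note that each of the cliques has at most one vertex in $X$. If it contains $v_i$, add $u_i$; this gives a clique by the definition of $G'$. The remaining cliques lie in $B$, and they must be matched to the equally many remaining vertices of $A'$, of which there are at least $(1-3\zeta)m$.

Call a clique and a vertex \emph{incompatible} if their union is not a clique of $G$. Each remaining clique or vertex is incompatible with at most $0.7m$ objects on the other side, and with at most $k\zeta m$ if it involves no bad vertex. If Hall's condition fails, there are non-empty, mutually incompatible sets on the two sides with total size above $(1-3\zeta)m$. Each has size at most $0.7m$, so each has size at least $m/4$. Then each has a member involving no bad vertex, so both have size at most $k\zeta m$, a contradiction.
\end{proof}

\section{Completing the proof of Theorem~\ref{main}}\label{sec:proof}

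Let $H$ be the graph of maximum degree $\Delta_1$, and let $G$ be the complement of the other graph. Put $k=\Delta_1+1$ and $m=\lfloor(n+1)/k\rfloor$. Then $\nD(G)\le m$ by \eqref{eq:bec}, and $n=km+r$ with $-1\le r\le k-2$. We must show that $G$ contains $H$. This is trivial for $k=1$. For $k=2$ we have $\delta(G)\ge(n-1)/2$, so $G$ has a Hamilton path, which contains $H$. So assume that $k\ge3$, and choose
\[1/n\ll\alpha\ll\gamma\ll\zeta\ll1/k.\]
This is possible for $n\ge\Delta_1^C$, as $k\le\Delta_1^2$. Every $K_k$ in $H$ is a component. Let $M$ be the number of these components, let $H'$ be the rest of $H$, and put $h=|H'|=n-kM$.

\medskip
\noindent{\bf Case 1: $h\ge\alpha m$.}
Apply Theorem~\ref{hs} with $m$ colours to the complement of $G$, after deleting $r$ vertices if $r>0$. This gives $m'=\lfloor n/k\rfloor\ge m-1$ disjoint copies of $K_k$ in $G$. Choose $M$ of them uniformly at random for the $K_k$-components of $H$, and let $U$ be the set of $h$ remaining vertices. For each vertex $x$,
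\[\E|U\cap\nN(x)|\le k+m(m'-M)/m'\le h/k+k+1.\]
By Hoeffding's inequality for sampling without replacement, the mean is exceeded by $h^{2/3}$ with probability at most $\exp(-2h^{1/3}/k)<1/n$. So for some choice we have $\nD(G[U])\le h/k+2h^{2/3}$. Then $G[U]$ contains $H'$ by Theorem~\ref{brooks}.

\medskip
\noindent{\bf Case 2: $h<\alpha m$.}
Put $q=m-M$, so that $h=kq+r$ and $0\le q\le\alpha m$. Let $G_k=G$. While $j\ge1$ and $G_j$ has a sparse set, apply Lemma~\ref{row} to $G_j$ to obtain a row $A_j$, a set $X_j$ and a graph $G_{j-1}$. Each of these graphs has $\nD\le m$, so the same parameters serve at every step. We stop at a graph $G_b$, where either $b=0$ or $G_b$ has no sparse set. By the bounds on the row sizes, $bm-1\le|G_b|\le(b+1/4)m$. Let $X=\bigcup_jX_j$, so $|X|\le k\zeta m$.

By Theorem~\ref{hs}, $H'$ splits into $k$ independent sets of size at least $q$, except that one has size $q-1$ if $r=-1$. Assign distinct classes $I_{b+1},\dots,I_k$ to the rows so that
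\[d_j:=M+|I_j|-|A_j|\ge0\quad\text{for all }b<j\le k.\]
Any class of size at least $q$ is suitable for any row. A class of size $q-1$ need only be used if $r=-1$ and $b=0$. In that case some row has size at most $m-1$, and we assign the class to it.

Now add unassigned vertices of $H'$ to the sets $I_j$ for as long as these remain independent, and update the $d_j$, which can only increase. Let $H_b$ be the graph induced by the vertices still unassigned. Each of them has a neighbour in every $I_j$, so $\Delta(H_b)\le b-1$ if $b\ge1$, and $H_b$ is empty if $b=0$. For $b\le j\le k$ put
\[H_j=H'[V(H_b)\cup I_{b+1}\cup\dots\cup I_j],\qquad s_j=|G_j|-|H_j|-jM.\]
Then $s_k=0$ and $s_{j-1}=s_j+d_j$, so every $s_j$ is non-negative.

We show by induction on $j=b,\dots,k$ that $H_j$ embeds in $G_j-X$ so that the rest of $G_j$ has a $(j,M)$-packing. Such a packing has exactly $s_j$ large cliques. For $j=b\ge1$ this is Lemma~\ref{lastrow}, and for $j=b=0$ it holds because $|G_0|\le M$.

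Suppose that it holds for $j-1$. By Lemma~\ref{row}(i), each vertex in the image of $H_{j-1}$ has at most $\zeta m$ non-neighbours in $A_j$. So we can extend the embedding greedily to $H_j$, sending $I_j$ into $A_j\sm X$. This leaves $M-d_j$ vertices of $A_j$. Since $s_{j-1}\ge d_j$, we can set aside $d_j$ large cliques of the $(j-1,M)$-packing; these already have $j$ vertices. By Lemma~\ref{row}(ii), we can add one remaining vertex of $A_j$ to each of the other $M-d_j$ cliques. The result is the required $(j,M)$-packing.

For $j=k$ there are no large cliques, since $s_k=0$. So $G$ contains $H'$ together with $M$ further disjoint copies of $K_k$, that is, $G$ contains $H$. \qed

\section{Concluding remarks}

We have not tried to optimise $C$. The whole conjecture would require $n$ as small as about $k^2$, and our method does not reach that far. In Lemma~\ref{almost} we lose up to $2d$ vertices in each level, and $d$ must be large enough to detect a surplus which is a negative power of $k$. Together these already force $n$ to be a much higher power of $k$.

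\begin{thebibliography}{99}
\bibitem{AB} M.~Aigner and S.~Brandt, Embedding arbitrary graphs of maximum degree two, \emph{J. London Math. Soc.} 48 (1993).
\bibitem{AF} N.~Alon and E.~Fischer, 2-factors in dense graphs, \emph{Discrete Math.} 152 (1996).
\bibitem{AS} N.~Alon and J.~Spencer, \emph{The Probabilistic Method}, 4th ed., Wiley, 2016.
\bibitem{BE} B.~Bollob\'as and S.~E.~Eldridge, Packings of graphs and applications to computational complexity, \emph{J. Combin. Theory Ser. B} 25 (1978).
\bibitem{BKN} B.~Bollob\'as, A.~Kostochka and K.~Nakprasit, Packing $d$-degenerate graphs, \emph{J. Combin. Theory Ser. B} 98 (2008).
\bibitem{BMPP} J.~B\"ottcher, R.~Montgomery, O.~Parczyk and Y.~Person, Embedding spanning bounded degree graphs in randomly perturbed graphs, \emph{Mathematika} 66 (2020).
\bibitem{CK} W.~Cames van Batenburg and R.~J.~Kang, The Bollob\'as--Eldridge--Catlin conjecture for even girth at least 10, arXiv:1703.05149.
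\bibitem{Ca} P.~A.~Catlin, \emph{Embedding subgraphs and coloring graphs under extremal degree conditions}, PhD thesis, Ohio State University, 1976.
\bibitem{Cs} B.~Csaba, On the Bollob\'as--Eldridge conjecture for bipartite graphs, \emph{Combin. Probab. Comput.} 16 (2007).
\bibitem{CSS} B.~Csaba, A.~Shokoufandeh and E.~Szemer\'edi, Proof of a conjecture of Bollob\'as and Eldridge for graphs of maximum degree three, \emph{Combinatorica} 23 (2003).
\bibitem{HS} A.~Hajnal and E.~Szemer\'edi, Proof of a conjecture of P.~Erd\H{o}s, in \emph{Combinatorial Theory and its Applications II}, North-Holland, 1970.
\bibitem{JL} W.~B.~Johnson and J.~Lindenstrauss, Extensions of Lipschitz mappings into a Hilbert space, \emph{Contemp. Math.} 26 (1984).
\bibitem{KKY} H.~Kaul, A.~Kostochka and G.~Yu, On a graph packing conjecture by Bollob\'as, Eldridge and Catlin, \emph{Combinatorica} 28 (2008).
\bibitem{KM} P.~Keevash and R.~Mycroft, A multipartite Hajnal--Szemer\'edi theorem, \emph{J. Combin. Theory Ser. B} 114 (2015).
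\bibitem{KM2} P.~Keevash and R.~Mycroft, A geometric theory for hypergraph matching, \emph{Mem. Amer. Math. Soc.} 233 (2015).
\bibitem{Ku} G.~Kun, The asymptotical version of the Bollob\'as--Catlin--Eldridge conjecture, talk abstract, Random Structures and Algorithms conference, 2009.
\bibitem{LY} J.~Lin and H.~Yang, Packing sufficiently large graphs with one bounded maximum degree, arXiv:2612.05794.
\bibitem{Os} P.~A.~Ostrand, Dimension of metric spaces and Hilbert's problem 13, \emph{Bull. Amer. Math. Soc.} 71 (1965).
\bibitem{RRS} V.~R\"odl, A.~Ruci\'nski and E.~Szemer\'edi, A Dirac-type theorem for 3-uniform hypergraphs, \emph{Combin. Probab. Comput.} 15 (2006).
\bibitem{SS} N.~Sauer and J.~Spencer, Edge disjoint placement of graphs, \emph{J. Combin. Theory Ser. B} 25 (1978).
\end{thebibliography}

\end{document}
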